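\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newenvironment{pf}[1][Proof]{\noindent\underline{#1}: }{\ $\blacksquare$\par\medskip}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rU}{\mathrm{U}}
\newcommand{\rs}{\mathrm{rs}}

\title{An elementary proof of the Jacquet--Rallis\\ fundamental lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the Jacquet--Rallis fundamental lemma for Lie algebras over every non-Archimedean local field. The argument is self-contained and needs neither smooth transfer nor the Weil representation. It rests on an inversion formula, which is a change of variables on the linear side and a one-variable Gauss integral on the unitary side.
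\end{abstract}

\tableofcontents

\section{The fundamental lemma for Lie algebras: statement of the result}

Throughout, $F$ is a non-Archimedean local field of any characteristic, with ring of integers $\cO_F$, maximal ideal $\fp=\varpi\cO_F$, normalized valuation $\val$ and residue field of order $q$. Its unramified quadratic extension is $E$, with ring of integers $\cO_E$ and conjugation $x\mapsto\bar x$. For $n\geqslant 1$, let $\fh_n$ be the $F$-space of Hermitian matrices of size $n$, and let $\rU_{n-1}$ be the unitary group of the standard Hermitian form on $E^{n-1}$. Integral points of $\fh_n$ and $\rU_{n-1}$ are those with entries in $\cO_E$.

Let $e^*$ be the row vector $(0,\ldots,0,1)$ of length $n$ and let $e$ be its transpose. We regard $\GL_{n-1}$ as the subgroup of $\GL_n$ fixing $e$ and $e^*$. Then $\GL_{n-1}$ acts on $\gl_n$ and $\rU_{n-1}$ acts on $\fh_n$ by conjugation, and over $E$ these are the same action. The superscript $\rs$ marks the {\em relatively regular semi-simple} elements, those with closed orbit and trivial stabilizer. Elements $X\in\fh_n^{\rs}(F)$ and $Y\in\gl_n^{\rs}(F)$ {\em match} when they lie in the same $\GL_{n-1}(E)$-orbit of $\gl_n(E)$.

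For $Y\in\gl_n^{\rs}(F)$, the matrix $\kappa(Y)$ with rows $e^*,e^*Y,\ldots,e^*Y^{n-1}$ is invertible (see (A) below), and the transfer factor is $\omega(Y)=(-1)^{\val\det\kappa(Y)}$. The orbital integrals to be compared are
\begin{align*}
O_{\rU}(X)&=\int_{\rU_{n-1}(F)}\mathbf 1_{\fh_n(\cO_F)}(\gamma^{-1}X\gamma)\,d\gamma,\\
O_{\GL}(Y)&=\int_{\GL_{n-1}(F)}\mathbf 1_{\gl_n(\cO_F)}(\gamma^{-1}Y\gamma)\,\omega(\gamma^{-1}Y\gamma)\,d\gamma,
\end{align*}
for the Haar measures giving mass one to $\rU_{n-1}(\cO_F)$ and $\GL_{n-1}(\cO_F)$.

\begin{theo}\label{main}
Let $Y\in\gl_n^{\rs}(F)$.
\begin{enumerate}[(i)]
\item If $X\in\fh_n^{\rs}(F)$ matches $Y$, then $O_{\GL}(Y)=O_{\rU}(X)$.
\item If no element of $\fh_n^{\rs}(F)$ matches $Y$, then $O_{\GL}(Y)=0$.
\end{enumerate}
\end{theo}

This was conjectured by Jacquet and Rallis \cite{JR}. Yun \cite{Yu} proved it by geometric methods when $F$ has odd characteristic greater than $n$, and Gordon's appendix to his paper covers $p$-adic fields for large $p$. Beuzart-Plessis \cite{BP} found a local proof for all $F$ of characteristic zero, and W. Zhang \cite{Zha2} a global one under restrictions on the residue field. Bartling and Ito \cite{BI} point out that the method of close fields carries the group version over to all positive characteristics. What is new here is thus the proof.

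The argument of \cite{BP}, the simplest we know of, is short once one grants Zhang's theorem that a partial Fourier transform preserves smooth transfer up to a constant \cite[Theorem 4.17]{Zha1}, together with the value of that constant \cite{Chau}. In \cite{Zha1} the compatibility with Fourier transforms is obtained from a local relative trace formula and an identity between Kloosterman integrals. It is what allows \cite{BP} to glue two Weil representations of $\mathrm{SL}_2(F)$ on spaces of orbital integrals.

We keep the plan of \cite{BP}, which goes back to Jacquet \cite{Ja2}: induction restricts the support of the difference of the two sides, and an uncertainty principle makes it vanish. But we take the Fourier transform of the orbital integrals themselves, as functions of an invariant, instead of transforming test functions. Each side is then seen, separately, to satisfy one and the same formula relating its values at $a$ and $a^{-1}$ (Proposition \ref{inv}). No comparison theorem is needed, and the representation of $\mathrm{SL}_2(F)$ gives way to an inequality $m\leqslant m/q$ for a supremum. The induction step becomes the exchange of two polynomials.

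Several other ideas are borrowed. The translation into lattice counting in Section \ref{ideals} is a variant of \cite[\S 2]{Yu}. Inversion formulas for orbital integrals are the main tool of Jacquet's work on Kloosterman integrals \cite{Ja1}. Fixing a characteristic polynomial and working in the algebra it defines is familiar from \cite{Xi} and \cite{Zha2}. Closest to Section \ref{fourier} is the work of Mao and Wan \cite{MW}, who adapt \cite{BP} to orthogonal groups and prove the analogue of Zhang's theorem by integrating over a centralizer and comparing two kernels. Finally, Lemma \ref{gauss} is a case of Weil's formula for quadratic characters \cite{We}, and Lemma \ref{poly} is a weak form of P\'olya's bound for integer-valued polynomials \cite{Po}. No result from any of these papers is assumed below.

\section{Orbital integrals and ideals of a finite ring}\label{ideals}

Write $\ell$ for the length of an $\cO_F$-module. For a commutative $\cO_F$-algebra $M$ of finite length, put
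$$\alpha(M)=\sum_{I\text{ ideal of }M}(-1)^{\ell(M/I)},\qquad
\beta(M)=\#\{J\text{ ideal of }M\otimes_{\cO_F}\cO_E\mid \Ann(J)=\bar J\}.$$
In this section we reduce Theorem \ref{main} to the following identity.

\begin{theo}\label{ring}
Let $f,g\in\cO_F[T]$ be coprime in $F[T]$, with $f$ monic, and let $M=\cO_F[T]/(f,g)$. Then $\alpha(M)=\beta(M)$.
\end{theo}

We use two standard facts, whose proofs we recall.
\begin{enumerate}[(A)]
\item {\em For $Y\in\gl_n^{\rs}(F)$, the families $(Y^ie)_{0\leqslant i<n}$ and $(e^*Y^i)_{0\leqslant i<n}$ are bases.} Suppose that $W=F[Y]e$ is a proper subspace, and choose a complement $W'\subset\ker e^*$. Let $\lambda(t)\in\GL_{n-1}$ act by $1$ on $W$ and by $t$ on $W'$. As $t\to0$, $\lambda(t)^{-1}Y\lambda(t)$ tends to a point fixed by $\lambda$, which cannot happen in a closed orbit with trivial stabilizers. For the second family, transpose.

\item {\em A lattice in a nondegenerate Hermitian space over $E$ has an orthogonal basis, and a self-dual lattice has an orthonormal one.} Scale the form $h$ so that its values on the lattice generate $\cO_E$. Since $\Tr_{E/F}\cO_E=\cO_F$ and $\Tr_{E/F}h(x,y)=h(x+y,x+y)-h(x,x)-h(y,y)$, some $h(x,x)$ is a unit. Split off $\cO_Ex$ and repeat. For the second claim, note that every unit of $\cO_F$ is a norm from $\cO_E^\times$.
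\end{enumerate}

To a monic $f\in\cO_F[T]$ of degree $n\geqslant1$ we attach the rings
$$R=\cO_F[T]/(f)\subset A=F[T]/(f),\qquad R_E=\cO_E[T]/(f)\subset A_E=E[T]/(f).$$
Conjugation acts on the coefficients. A {\em fractional ideal} of $R$ (resp. $R_E$) is a $T$-stable $\cO_F$-lattice in $A$ (resp. $\cO_E$-lattice in $A_E$). Let $\tau(x)$ be the coefficient of $T^{n-1}$ when $x\in A_E$ is written in the basis $1,T,\ldots,T^{n-1}$. The matrix $(\tau(T^{i+j}))_{0\leqslant i,j<n}$ is integral, with ones on the antidiagonal and zeros above it. Hence {\em $R$ and $R_E$ are self-dual for the bilinear form $\tau(xy)$}.

Each $g\in A^\times$ defines a nondegenerate Hermitian form $h_g(x,y)=\tau(gx\bar y)$ on $A_E$. Let $\cS_g$ be the set of fractional ideals of $R_E$ that are self-dual for $h_g$. We define two functions on $A^\times$ by
$$\alpha_f(g)=\sum_{\substack{I\text{ ideal of }R\\ g\in I}}(-1)^{\ell(R/I)},\qquad \beta_f(g)=\#\{\Lambda\in\cS_g\mid 1\in\Lambda\}.$$

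\begin{lem}\label{dict}
The functions $\alpha_f$ and $\beta_f$ vanish outside $R$. For $g\in R\cap A^\times$ we have $\alpha_f(g)=\alpha(R/gR)$ and $\beta_f(g)=\beta(R/gR)$.
\end{lem}

\begin{pf}
This is clear for $\alpha_f$. By the self-duality of $R_E$, the $h_g$-dual of a fractional ideal $\Lambda$ is $\Lambda^\vee=\{y\mid g\bar y\Lambda\subset R_E\}$. So $1\in\Lambda=\Lambda^\vee$ forces $gR_E\subset g\Lambda\subset R_E$, and in particular $g\in R$. Conversely, let $J$ be an ideal between $gR_E$ and $R_E$, and put $\Lambda=g^{-1}J$. Then $1\in\Lambda$ and $g\Lambda^\vee=\{z\mid\bar zJ\subset gR_E\}$, a subset of $R_E$ because $g\in J$. Thus $\Lambda^\vee=\Lambda$ exactly when the annihilator of $J/gR_E$ in $R_E/gR_E$ is $\bar J/gR_E$.
\end{pf}

\begin{pf}[Proof that Theorem \ref{ring} implies Theorem \ref{main}]
Let $f$ and $g$ be the characteristic polynomials of $Y$ and of its upper left block of size $n-1$. They are invariant under $\GL_{n-1}(E)$, so all the integrals in Theorem \ref{main} vanish unless $f,g\in\cO_F[T]$, which we now assume. By (A), the map $x\mapsto x(Y)e$ identifies $A$ with $F^n$, multiplication by $T$ with $Y$, and $1$ with $e$. Cramer's rule gives $e^*(T-Y)^{-1}e=g/f$. Expanding in powers of $T^{-1}$, we see that for a polynomial $x$ the number $e^*x(Y)e$ is the coefficient of $T^{-1}$ in $gx/f$. That is,
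\begin{equation}\label{cramer}
e^*x(Y)e=\tau(gx).
\end{equation}
So $\kappa(Y)$ is the map $x\mapsto(\tau(gxT^i))_{0\leqslant i<n}$. It is injective by (A), whence $g\in A^\times$, and it carries $g^{-1}R$ onto $\cO_F^n$. Theorem \ref{ring} and Lemma \ref{dict} give $\alpha_f(g)=\beta_f(g)$.

The map $\gamma\mapsto L=\gamma\cO_F^n$ identifies $\GL_{n-1}(F)/\GL_{n-1}(\cO_F)$ with the set of lattices such that $e\in L$ and $e^*L\subset\cO_F$, since these conditions say that $L=(L\cap\ker e^*)\oplus\cO_Fe$. The matrix $\gamma^{-1}Y\gamma$ is integral if and only if $YL\subset L$. The lattices contributing to $O_{\GL}(Y)$ are therefore the fractional ideals with $R\subset L\subset g^{-1}R$. For these, $\kappa(\gamma^{-1}Y\gamma)=\kappa(Y)\gamma$ has determinant of valuation $\ell(\cO_F^n/\kappa(Y)L)=\ell(R/gL)$. Putting $I=gL$, we obtain
$$O_{\GL}(Y)=\alpha_f(g).$$

Suppose that $X$ matches $Y$. Then $x\mapsto x(X)e$ is an isomorphism $A_E\to E^n$, and \eqref{cramer} holds for $X$. As $X$ is Hermitian, the standard form pulls back to $e^*\bar y(X)x(X)e=h_g(x,y)$. A self-dual lattice containing $e$ is the sum of $\cO_Ee$ and a self-dual lattice of $E^{n-1}$. So by (B), $\gamma\mapsto\gamma\cO_E^n$ identifies $\rU_{n-1}(F)/\rU_{n-1}(\cO_F)$ with the set of such lattices, and $O_{\rU}(X)$ counts those stable under $X$. Hence
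$$O_{\rU}(X)=\beta_f(g),$$
which proves (i).

For (ii), suppose that $O_{\GL}(Y)\neq0$. Then $\beta_f(g)\neq0$, so some lattice containing $1$ is self-dual for $h_g$. Since $h_g(1,1)=\tau(g)=1$, it has by (B) an orthonormal basis whose last vector is $1$. The last coordinate in this basis is $h_g(x,1)=\tau(gx)$. Under the identification $A_E=E^n$ given by $Y$, the matrix $\delta$ of this basis therefore fixes $e$ and $e^*$, so $\delta\in\GL_{n-1}(E)$. Multiplication by $T$ is self-adjoint, so $\delta^{-1}Y\delta$ is Hermitian, and it matches $Y$.
\end{pf}

\section{The induction: exchanging $f$ and $g$}

The proof of Theorem \ref{ring} is by induction on $n=\deg f$. If $n=0$, then $M=0$ and $\alpha(M)=\beta(M)=1$. Let $n\geqslant1$, and grant the theorem in degree $n-1$.

We may take $f$ separable. Indeed, write $\varpi^k=uf+vg$ with $u,v\in\cO_F[T]$, and choose a separable monic $f_1$ of degree $n$ congruent to $f$ modulo $\varpi^{k+1}$. Then $uf_1+vg=\varpi^k(1+\varpi w)$ with $w\in\cO_F[T]$, and $1+\varpi w$ is invertible modulo $f_1$. So the ideals $(f_1,g)$ and $(f,g)$ both contain $\varpi^k$, and hence are equal.

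From now on $f$ is separable and fixed, while $g$ varies in $A^\times$. By Lemma \ref{dict}, we must show that
$$\Phi=\alpha_f-\beta_f$$
is zero.

\begin{lem}\label{supp}
If $\tau(g)\notin\fp$, then $\Phi(g)=0$.
\end{lem}

\begin{pf}
By Lemma \ref{dict} we may assume that $g\in R$. Then $\tau(g)$ is a unit, and $g/\tau(g)$ is represented by a monic $g_1\in\cO_F[T]$ of degree $n-1$. We have $R/gR=\cO_F[T]/(g_1,f)$, and the induction hypothesis applies to the pair $(g_1,f)$.
\end{pf}

\section{Fourier transforms and inversion}\label{fourier}

Fix a character $\psi$ of $F$ that is trivial on $\cO_F$ and nontrivial on $\fp^{-1}$. For an invertible Hermitian matrix $H$ of size $n$, put
$$G(H)=\int_{\cO_E^n}\psi({}^t\bar xHx)\,dx,\qquad\text{where }\vol(\cO_E^n)=1.$$

\begin{lem}\label{gauss}
We have $G(H)=(-q)^{\val\det H}\,G(H^{-1})$.
\end{lem}

\begin{pf}
Neither side changes when $H$ is replaced by ${}^t\bar kHk$ with $k\in\GL_n(\cO_E)$. By (B) we may thus take $H$ diagonal, and then of size one, say $H=t\in F^\times$. The norm maps $\cO_E^\times$, of volume $1-q^{-2}$, onto $\cO_F^\times$, of volume $1-q^{-1}$. By scaling, the image of the Haar measure of $\cO_E$ under the norm has density $1+q^{-1}$ at the elements of $\cO_F$ of even valuation, and $0$ at those of odd valuation. This density is $(1+q^{-1})\sum_{j\geqslant0}(-1)^j\mathbf 1_{\fp^j}$, so
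$$G(t)=(1+q^{-1})\sum_{j\geqslant\max(0,-\val t)}(-q)^{-j}=(-q)^{\min(0,\val t)}.$$
It follows that $G(t)/G(t^{-1})=(-q)^{\val t}$.
\end{pf}

For $a\in A$, let $N(a)\in F$ be the determinant of multiplication by $a$. We give $A$ the additive Haar measure with $\vol(R)=1$. The complement of $A^\times$ is a null set, and for an integrable function $\phi$ we put
$$\widehat\phi(a)=\int_A\phi(g)\,\psi(\tau(ag))\,dg,\qquad a\in A.$$

\begin{prop}\label{inv}
Each of the functions $\phi=\alpha_f$ and $\phi=\beta_f$ is integrable and satisfies
\begin{equation}\label{FE}
\widehat\phi(a)=(-q)^{\val N(a)}\,\widehat\phi(a^{-1}),\qquad a\in A^\times.
\end{equation}
\end{prop}

\begin{pf}
Recall first that the fractional ideals of $R$ form finitely many classes modulo $A^\times$. Indeed, as $f$ is separable, the maximal order $\widetilde R$ of $A$ is a product of discrete valuation rings, and $\varpi^c\widetilde R\subset R$ for some $c$. Every class thus contains an $L$ with $\widetilde RL=\widetilde R$, and then $\varpi^c\widetilde R\subset L\subset\widetilde R$. The same holds for $R_E$.

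\medskip
\noindent{\em The linear side.} On $A^\times$ we have $\alpha_f=\sum_I(-1)^{\ell(R/I)}\mathbf 1_I$, where $I$ runs over the ideals of finite index in $R$. The series $\sum_I\vol(I)$ converges. To see this it suffices to consider the ideals $I=x_IL$ in the class of one fractional ideal $L\ni1$. The sets $x_IR^\times\subset R$ are then disjoint, and their volumes are a fixed positive multiple of $\vol(I)$.

So $\alpha_f$ is integrable and may be transformed term by term. The transform of $\mathbf 1_I$ is $q^{-\ell(R/I)}\mathbf 1_L$, where $L$ is the dual of $I$ for $\tau(xy)$. These duals are exactly the fractional ideals containing $1$. For any lattice $L$ define $d(L)$ by $\vol(L)=q^{d(L)}$, so that $d(L)=\ell(R/I)$ for the dual of $I$. We get
$$\widehat{\alpha_f}(a)=\sum_{L\,\ni\,1,\,a}(-q)^{-d(L)},$$
a sum over the fractional ideals containing both $1$ and $a$. Substitute $L=aL'$. Then $L'$ runs over the fractional ideals containing $a^{-1}$ and $1$, and $d(L)=d(L')-\val N(a)$. This is \eqref{FE}.

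\medskip
\noindent{\em The unitary side.} The norm $x\mapsto x\bar x$ is an open homomorphism $A_E^\times\to A^\times$, since its differential at $1$ is the trace, which is onto. Let $A_E^\times$ act on the set of pairs $(g,\Lambda)$, with $g\in A^\times$ and $\Lambda\in\cS_g$, by
$$x\cdot(g,\Lambda)=(gx\bar x,\,x^{-1}\Lambda).$$
There are finitely many orbits. Indeed, $\Lambda$ can be moved into a finite list. Once $\Lambda$ is fixed, so is its $h_1$-dual $g\Lambda$. This confines $g$ to one coset of the compact group $\{u\in A^\times\mid u\Lambda=\Lambda\}$, in which the norms from $R_E^\times$ form an open subgroup, hence one of finite index.

Let $(g_j,\Lambda_j)$ represent the orbits. The stabilizer $K_j$ of $(g_j,\Lambda_j)$ is a compact open subgroup of the kernel of the norm. Sorting by orbit the pairs $(g,\Lambda)$ with $1\in\Lambda$ gives
$$\beta_f(g)=\sum_j\#\{x\in A_E^\times/K_j\mid x\in\Lambda_j,\ g_jx\bar x=g\}.$$
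The norm induces a local isomorphism of groups $A_E^\times/K_j\to A^\times$. So, up to a constant factor, the substitution $g=g_jx\bar x$ locally identifies the multiplicative Haar measures $dx/|N(x\bar x)|_F$ and $dg/|N(g)|_F$. The two denominators have constant ratio, so the same is true of the measures induced by the additive Haar measures $dx$ and $dg$. Consequently $\beta_f$ is integrable, and there are constants $c_j>0$, independent of $a$, such that
$$\widehat{\beta_f}(a)=\sum_jc_j\int_{\Lambda_j}\psi(\tau(ag_jx\bar x))\,dx=\sum_jc_j\int_{\Lambda_j}\psi(h_{g_j}(ax,x))\,dx.$$
Choose an $h_{g_j}$-orthonormal basis of $\Lambda_j$. In it, multiplication by $a\in A^\times$ has a Hermitian matrix $H_j(a)$ of determinant $N(a)$, and $H_j(a^{-1})=H_j(a)^{-1}$. The $j$-th integral is $\vol(\Lambda_j)\,G(H_j(a))$, so it satisfies \eqref{FE} by Lemma \ref{gauss}.
\end{pf}

\section{Conclusion of the proof}

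\begin{lem}\label{poly}
If $P\in F[T]$ is monic of degree $n\geqslant1$, then $\val P(t)\leqslant-1$ for some $t\in\fp^{-1}$.
\end{lem}

\begin{pf}
Write $P(s/\varpi)=\varpi^{-n}\prod_{i=1}^n(s-z_i)$ over an algebraic closure of $F$, to which we extend $\val$. We choose $s=\sum_{k\geqslant0}\epsilon_k\varpi^k$, with $\epsilon_k\in\{0,1\}$, one digit at a time. Put $Z_{-1}=\{1,\ldots,n\}$ and $Z_k=\{i\mid\val(s-z_i)>k\}$ for $k\geqslant0$. The set $Z_k$ depends only on $\epsilon_0,\ldots,\epsilon_k$, and the two values of $\epsilon_k$ give disjoint subsets of $Z_{k-1}$. Taking the smaller one each time, we get
$$\sum_{i=1}^n\val(s-z_i)\leqslant\sum_{k\geqslant0}\#Z_k\leqslant\sum_{k\geqslant0}\left\lfloor\frac n{2^{k+1}}\right\rfloor<n.$$
So $t=s/\varpi$ will do.
\end{pf}

By Proposition \ref{inv}, $\Phi$ is integrable and $\widehat\Phi$ satisfies \eqref{FE}. In particular $m=\sup_A|\widehat\Phi|$ is finite. By Lemma \ref{supp}, $\psi(t\tau(g))=1$ whenever $\Phi(g)\neq0$ and $t\in\fp^{-1}$. Hence
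$$\widehat\Phi(a+t)=\widehat\Phi(a),\qquad a\in A,\ t\in\fp^{-1}.$$
Let $a\in A$. The polynomial $t\mapsto N(a+t)$ is monic of degree $n$, so Lemma \ref{poly} provides $t\in\fp^{-1}$ with $\val N(a+t)\leqslant-1$. Then $a+t$ is invertible, and
$$|\widehat\Phi(a)|=|\widehat\Phi(a+t)|=q^{\val N(a+t)}\,\bigl|\widehat\Phi\bigl((a+t)^{-1}\bigr)\bigr|\leqslant m/q.$$
Thus $m\leqslant m/q$, so $\widehat\Phi=0$, and $\Phi$ vanishes almost everywhere. By Lemma \ref{dict}, $\Phi$ is constant on the cosets of the open subgroup $R^\times$ of $A^\times$, so it vanishes everywhere. This completes the induction and proves Theorem \ref{ring}, and with it Theorem \ref{main}. $\blacksquare$

\end{document}
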